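\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{xspace}
\usepackage[noend]{algorithmic}
\usepackage{algorithm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\len}{\mathsf{length}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\price}{\mathsf{price}}
\newcommand{\stree}{\mathsf{st}}
\newcommand{\sfor}{\mathsf{sf}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pcst}{\textsf{PCST}\xspace}
\newcommand{\pcs}{\textsf{PCS}\xspace}
\newcommand{\pctsp}{\textsf{PCTSP}\xspace}
\newcommand{\pcsf}{\textsf{PCSF}\xspace}
\newcommand{\spcsf}{\textsf{SPCSF}\xspace}
\newcommand{\prob}[1]{\textsf{#1}}
\newcommand{\algo}[1]{\textsc{#1}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
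\title{Prize-collecting Network Design on Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We reduce \prob{Submodular Prize-Collecting Steiner Forest} (\spcsf) on graphs excluding any fixed minor to the same problem on graphs of bounded treewidth, losing only $\eps$ in the approximation ratio. Bateni, Hajiaghayi and Marx gave such a reduction for planar and bounded-genus graphs. Among minor-closed classes, the new range is the largest possible unless $\mathrm{P}=\mathrm{NP}$. The main ingredient is a Steiner spanner for minor-free graphs: a subgraph, only a constant factor longer than a shortest Steiner tree of the terminals, that contains a $(1+\eps)$-approximate Steiner tree for every subset of them. It follows that \prob{Steiner Tree}, \prob{Steiner Forest} and \prob{Prize-Collecting Steiner Tree} have deterministic efficient PTASs on minor-free graphs. For the two tree problems, Le recently gave a randomized PTAS whose exponent depends on $\eps$; for \prob{Steiner Forest}, no PTAS was known. \prob{Prize-Collecting Steiner Forest} is APX-hard already at treewidth two, and we give a $(3/2+\eps)$-approximation for it on minor-free graphs. The best previous ratio was $2$, even on planar graphs.
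\end{abstract}

\section{Introduction}
In a prize-collecting problem, the designer of a network may leave a connection request unserved and pay a penalty instead. The central example is \prob{Prize-Collecting Steiner Forest} (\pcsf). Its input is a graph with edge lengths and a family of vertex pairs, called demands, each with a penalty. A solution is a forest, and it is charged its length plus the penalties of the demands that it fails to connect. In \prob{Submodular Prize-Collecting Steiner Forest} (\spcsf), the penalty is a monotone submodular function of the set of unconnected demands. When all demands share a vertex, \pcsf becomes \prob{Prize-Collecting Steiner Tree} (\pcst). Asking for a closed or an open walk in place of the tree gives \prob{Prize-Collecting TSP} (\pctsp) and \prob{Prize-Collecting Stroll} (\pcs). Prohibitive penalties give back \prob{Steiner Forest} and \prob{Steiner Tree}, which are APX-hard on general graphs~\cite{BP89}.

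On planar graphs, such problems are approached through a framework of Klein~\cite{Klein08}. One first finds a \emph{spanner}, a subgraph of length $O(\OPT)$ that contains a near-optimal solution. One then contracts a small fraction of the spanner so that its treewidth becomes bounded. This gave PTASs for \prob{Steiner Tree}~\cite{BKM09} and \prob{Steiner Forest}~\cite{BHM11}. Bateni, Hajiaghayi and Marx~\cite{BHM10} brought penalties into the framework. Their main theorem turns an $\alpha$-approximation for \spcsf on graphs of bounded treewidth into an $(\alpha+\eps)$-approximation on planar and bounded-genus graphs. They also proved that \pcsf is APX-hard on series-parallel graphs, and asked whether bounded treewidth allows a better ratio for it than general graphs do.

The contraction step works on all graphs that exclude a fixed minor~\cite{DHK11}. The obstacle has been the spanner, whose constructions for Steiner trees rely on an embedding in a surface~\cite{BKM09,BDT14}. In this paper we construct the spanner for every excluded minor, and so extend the reduction of~\cite{BHM10} to every proper minor-closed class. We also answer the question about \pcsf, with a ratio of $3/2+\eps$.

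\medskip
\textbf{Related work.}
Chekuri, Ene and Korula~\cite{CEK10} independently obtained the planar reduction for \pcst and \pcsf; see also the joint version~\cite{BCE11}. On general graphs, the ratio $2.54$ for \pcsf~\cite{HJ06} and \spcsf~\cite{HKKN10} was improved to $2$ by Ahmadi et al.~\cite{AGH23,AGH25}. To our knowledge, no better ratio was known for either problem on planar graphs or on graphs of bounded treewidth.

For minor-free graphs, light spanners were known when only \emph{distances} have to be preserved. Borradaile, Le and Wulff-Nilsen~\cite{BLW17} treated all pairs of vertices. Le~\cite{Le20} and Cohen-Addad, Filtser, Klein and Le~\cite{CFKL20} treated pairs of terminals, and the latter obtained constant lightness. Cohen-Addad~\cite{C22} gave a quasi-polynomial-time approximation scheme for \prob{Steiner Tree} that avoids spanners. Embeddings into polylogarithmic treewidth~\cite{CLPP23} give schemes of the same kind.

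\paragraph{Remark}
The closest work is a recent paper of Le~\cite{Le26}, which embeds minor-free graphs stochastically into treewidth $O(\log n/\eps)$ with expected distortion $1+\eps$. This gave the first PTASs on minor-free graphs for \prob{Steiner Tree} and \pcst, and also for problems such as $k$-MST that we do not treat. Those schemes are randomized, and the degree of their running time grows with $1/\eps$. They need an algorithm that is single-exponential in the treewidth, and \prob{Steiner Forest} is not among the problems covered. Our reduction is deterministic and reaches treewidth independent of $n$, so it can use any algorithm for bounded treewidth. We do not use the results of~\cite{Le26}.

\section{Contributions}
An instance of \spcsf is a triple $\I=(G,\D,\pi)$. Here $G=(V,E)$ is an undirected graph with nonnegative rational edge lengths $c_e$, and $\D$ is a family of pairs of vertices. The function $\pi:2^\D\to\mathbb{Q}_{\ge0}$ is monotone and submodular, and is given by a value oracle. Subtracting a constant, we assume $\pi(\emptyset)=0$. A subgraph $F$ \emph{satisfies} a demand if it connects its two vertices. We write $U_F$ for the set of demands that $F$ does not satisfy, and the goal is to minimize
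\[
\cost(F):=\len(F)+\pi(U_F).
\]
In \pcsf the function $\pi$ is additive. In \pcst, \pctsp and \pcs all demands contain a common root; the unrooted versions are solved by trying every root. We write $\stree_G(S)$ for the minimum length of a connected subgraph of $G$ that contains the vertex set $S$. Further conventions are in Appendix~\ref{app:defs}.

We say that an algorithm for $K_h$-minor-free graphs is \emph{efficient} if it runs in time $f\cdot|\I|^{g(h)}$, where $|\I|$ is the input size and $f$ depends only on $h$ and the accuracy parameters. All algorithms in this paper are deterministic. The main theorem is the following.

\begin{theorem}\label{thm:main}
For all $h$, $\alpha\ge1$ and $\eps>0$ there is a number $w$ such that an $\alpha$-approximation algorithm for \spcsf on graphs of treewidth at most $w$ gives an $(\alpha+\eps)$-approximation algorithm for \spcsf on $K_h$-minor-free graphs. The reduction is efficient and makes one call to the given algorithm. The same holds with \pcsf, \pcst, \pctsp, \pcs, \prob{Steiner Forest} or \prob{Steiner Tree} in place of \spcsf.
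\end{theorem}

The only minor-closed class left out is the class of all graphs. There the statement fails unless $\mathrm{P}=\mathrm{NP}$, because \prob{Steiner Tree} is APX-hard in general and polynomial for bounded treewidth. The new ingredient of the proof is a structural result.

\begin{theorem}\label{thm:spanner}
For all $h$ and $0<\eps\le1$ there is a constant $C(h,\eps)\le\exp(h\,2^{O(1/\eps)})$ with the following property. Given a connected $K_h$-minor-free graph $G$ and a set $T$ of terminals, we can efficiently compute a subgraph $H$ such that
\begin{enumerate}
\item $\len(H)\le C(h,\eps)\cdot\stree_G(T)$, and
\item $\stree_H(S)\le(1+\eps)\,\stree_G(S)$ for every $S\subseteq T$.
\end{enumerate}
\end{theorem}

Excluding a minor is necessary here, even for classes that are not minor-closed. Suppose that $G$ has a $K_t$ minor. Give length $0$ to the edges inside the branch sets, length $1$ to one edge between each two branch sets, and length $2$ to all other edges. Put one terminal in each branch set. Then $\stree_G(T)\le t-1$, but for $\eps<1$ the second property forces all $\binom t2$ unit edges into $H$.

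Theorem~\ref{thm:spanner} is proved in two parts. By a theorem of Borchers and Du~\cite{BD97}, it is enough to handle sets $S$ of bounded size. Section~\ref{sec:single} does this for a single length scale. It uses the metric weak coloring numbers of Bourneuf and Pilipczuk~\cite{BP25}, which come from the buffered cop decomposition of Chang et al.~\cite{CCL24}. We show that every small Steiner tree can be cut into a few pieces, each of which has all its leaves close to the constantly many \emph{hubs} of one terminal. The result is a weighted counterpart of the tree closure lemma of Eiben et al.~\cite{EKM19} for unweighted sparse graphs. Section~\ref{sec:multi} combines the scales without losing a logarithmic factor. For pairs of terminals, reductions of this kind are due to Le~\cite{Le20} and Le and Solomon~\cite{LS23}, and we borrow from them and from~\cite{BLW17} the idea of charging each scale to the drop of a potential. Our potential is the length of an auxiliary tree. Where this tree is almost a shortest path, it is already a good Steiner tree for all nearby terminals. Everywhere else it can be shortened, and the saving pays for the single-scale construction.

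Section~\ref{sec:ptas} combines the reduction with known algorithms for bounded treewidth.

\begin{theorem}\label{thm:ptas}
For every $h$, the problems \prob{Steiner Tree}, \prob{Steiner Forest}, \pcst, \pctsp and \pcs admit efficient PTASs on $K_h$-minor-free graphs.
\end{theorem}

For \pctsp and \pcs only distances matter, so these two cases can also be assembled from~\cite{BHM10,CFKL20,DHK11}. For the other three we use the full strength of Theorem~\ref{thm:spanner}.

No PTAS can be expected for \pcsf. In Section~\ref{sec:pcsf} we show that it can still be approximated well below the general ratio of $2$.

\begin{theorem}\label{thm:pcsf}
For all fixed $h$ and $\eps>0$, there is a polynomial-time $(3/2+\eps)$-approximation algorithm for \pcsf on $K_h$-minor-free graphs, and in particular on planar graphs and on graphs of bounded treewidth.
\end{theorem}

The difficulty in \pcsf is that a penalty depends on two vertices, which may be far apart in a tree decomposition. We replace ``the demand is satisfied'' by two conditions, one for each of its vertices, that a dynamic program can test separately. A linear program then balances the two conditions.

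The range of graph classes in Theorems~\ref{thm:main} and~\ref{thm:spanner} is exact, but we do not claim that the constants are. We leave open whether $C(h,\eps)$ can be made polynomial in $1/\eps$, as is known for planar graphs when an additive error of $\eps\,\stree_G(T)$ is allowed~\cite{PPSL18}. We also do not know whether $3/2$ is the right ratio for \pcsf, or whether the ratio $2$ can be beaten for \spcsf. By Theorem~\ref{thm:main}, the last two questions only need to be settled for bounded treewidth.

\section{Reduction to the bounded-treewidth case}\label{sec:reduce}
This section proves Theorem~\ref{thm:main}, except for tours and strolls, which are treated in Section~\ref{sec:ptas}. We keep the three-step plan of~\cite{BHM10}.
\begin{enumerate}
\item We give up a set $U$ of demands, so that the others can be connected with length $O(\OPT)$.
\item We split the remaining demands into groups, each spanned by one tree.
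\item We build a spanner for each group and contract a small part of the union of the spanners.
\end{enumerate}
The first two steps work in all graphs. The first is a variant of \cite[Theorem~4]{BHM10} that applies to every subgraph and not just to an optimal one. We give a short proof in Section~\ref{sec:restrict}.

\begin{theorem}\label{thm:restrict}
Given $(G,\D,\pi)$ and $0<\gamma\le1$, we can compute in polynomial time a set $U\subseteq\D$ and a forest $F_0$ satisfying $\D\setminus U$ such that, for every subgraph $F$,
\begin{enumerate}
\item $\len(F_0)\le 4\gamma^{-1}\cost(F)$, and
\item $\pi(U\cup U_F)\le\pi(U_F)+\gamma\,\len(F)$.
\end{enumerate}
\end{theorem}

The second step is the prize-collecting clustering of~\cite{BHM11}. Let $\sfor(\D')$ be the minimum length of a forest of $G$ that satisfies $\D'$.

\begin{theorem}[{\cite{BHM11}, \cite[Theorem~5]{BHM10}}]\label{thm:break}
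Given a forest $F_0$ satisfying $\D'$ and $\gamma>0$, we can compute in polynomial time a partition of $\D'$ into sets $\D_i$, and trees $\hat T_i$ containing the vertices of the demands in $\D_i$, such that
\begin{enumerate}
\item $\sum_i\len(\hat T_i)\le(2/\gamma+1)\len(F_0)$, and
\item $\sum_i\sfor(\D^*\cap\D_i)\le(1+\gamma)\,\sfor(\D^*)$ for every $\D^*\subseteq\D'$.\footnote{In~\cite{BHM10} this is stated for the demands satisfied by an optimal solution. The algorithm does not look at the penalties, so we may take them to be prohibitive on $\D^*$ and zero elsewhere, which gives the form above.}
\end{enumerate}
\end{theorem}

The third step uses Theorem~\ref{thm:spanner}, proved in Sections~\ref{sec:single} and~\ref{sec:multi}, and the following result.

\begin{theorem}[Demaine, Hajiaghayi and Kawarabayashi~\cite{DHK11}]\label{thm:contract}
Fix $h$. Given a $K_h$-minor-free graph and an integer $p\ge2$, we can partition its edges in polynomial time into $p$ classes such that contracting any one class leaves a graph of treewidth $O_h(p)$.
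\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} for trees and forests]
Let $\gamma:=\min\{1,\eps/(5\alpha)\}$ and $C:=C(h,\gamma)$. Obtain $U$ and $F_0$ from Theorem~\ref{thm:restrict}, and put
\[
\D':=\D\setminus U,\qquad \pi'(X):=\pi(X\cup U)-\pi(U)\quad\text{for }X\subseteq\D'.
\]
The function $\pi'$ is monotone and submodular, and it is additive if $\pi$ is. Apply Theorem~\ref{thm:break} to $F_0$ and $\D'$. For each $i$, apply Theorem~\ref{thm:spanner} with accuracy $\gamma$ to the vertices of the demands in $\D_i$, within their component of $G$. The union $H$ of these spanners has
\[
\len(H)\le C\,(2/\gamma+1)\,(4/\gamma)\,\OPT\le 12\,C\gamma^{-2}\,\OPT.
\]

Let $F^*$ be an optimal solution and $\D^*:=\D'\setminus U_{F^*}$. Take a shortest forest for each set $\D^*\cap\D_i$, and replace each of its components by a shortest tree of $H$ on the same terminals of $\D_i$. This gives a subgraph of $H$ that satisfies $\D^*$ and has length at most $(1+\gamma)^2\len(F^*)$. By the second part of Theorem~\ref{thm:restrict}, the optimum $\OPT'$ of $(H,\D',\pi')$ obeys
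\[
\OPT'+\pi(U)\le(1+\gamma)^2\len(F^*)+\pi(U\cup U_{F^*})\le(1+4\gamma)\,\OPT.
\]

Apply Theorem~\ref{thm:contract} to $H$ with $p:=\lceil12\,C\gamma^{-3}\rceil$, and let $E_0$ be the shortest class. Then $\len(E_0)\le\gamma\,\OPT$, and $H/E_0$ has treewidth at most a constant $w$. Contraction does not increase the optimum. Run the given algorithm on $(H/E_0,\D',\pi')$ and add $E_0$ to its output. The result costs at most
\[
\alpha\,\OPT'+\pi(U)+\gamma\,\OPT\le\bigl(\alpha(1+4\gamma)+\gamma\bigr)\OPT\le(\alpha+\eps)\,\OPT.
\]
The reduction preserves additive penalties and a common root, so it also applies to \pcsf and \pcst. For \prob{Steiner Forest} and \prob{Steiner Tree}, take $U=\emptyset$ and let $F_0$ be a $2$-approximate solution~\cite{GW95}.
\end{proof}

\subsection{Restricting the demands}\label{sec:restrict}
For a nonnegative vector $z$ indexed by $\D$, let $\hat\pi(z):=\int_0^\infty\pi(\{d:z_d>\theta\})\,d\theta$. This is the Lov\'asz extension of $\pi$. It is convex and positively homogeneous, hence subadditive, and $\hat\pi(\one_X)=\pi(X)$~\cite{Lov83}. We use the standard cut relaxation (see~\cite{HKKN10}) with the penalties scaled up:
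\begin{align*}
\text{minimize}\quad&\sum_e c_ex_e+\gamma^{-1}\hat\pi(z)\\
\text{subject to}\quad&x(\delta(S))+z_d\ge1&&\forall d\in\D,\ S\subseteq V\text{ with $S$ separating }d,\\
&x,z\ge0.
\end{align*}
The cut constraints are separated by minimum cut computations, and the epigraph of $\hat\pi$ by the greedy algorithm. So the program can be solved exactly in polynomial time~\cite{GLS88}.

\begin{proof}[Proof of Theorem~\ref{thm:restrict}]
Let $(x,z)$ be optimal and $U:=\{d:z_d\ge1/2\}$. The vector $2x$ is feasible for the cut relaxation of \prob{Steiner Forest} with demands $\D\setminus U$. The algorithm of~\cite{GW95} therefore finds a forest $F_0$ for these demands of length at most $4\sum_ec_ex_e$. For any subgraph $F$, the pair $(\one_F,\one_{U_F})$ is feasible and has value at most $\gamma^{-1}\cost(F)$. This proves the first part.

Choose $\tau\in(0,1/2]$ such that $z_d\le1/2-\tau$ for all $d\notin U$, and let $z^\circ:=z-\tau\one_U$. Comparing level sets gives $\hat\pi(z)=\hat\pi(z^\circ)+\tau\pi(U)$. The pair $(x+\tau\one_F,\ z^\circ+\tau\one_{U\cap U_F})$ is feasible, because only the demands in $U\setminus U_F$ lose $\tau$, and $F$ crosses every cut that separates such a demand. By the optimality of $(x,z)$ and the subadditivity of $\hat\pi$,
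\[
0\le\tau\,\len(F)+\gamma^{-1}\tau\bigl(\pi(U\cap U_F)-\pi(U)\bigr).
\]
Submodularity now gives $\pi(U\cup U_F)-\pi(U_F)\le\pi(U)-\pi(U\cap U_F)\le\gamma\,\len(F)$.
\end{proof}

\subsection{A spanner for one scale}\label{sec:single}
In this subsection and the next, $G$ is connected and $K_h$-minor-free. We assume that its lengths are positive integers. This loses nothing, since we can scale the lengths, contract the edges of length zero, and add those edges to $H$ at the end.

Consider a partition of $V$ whose parts are linearly ordered. A part $P'$ is \emph{weakly $L$-reachable} from a part $P$ if some path of length at most $L$ joins a vertex of $P$ to a vertex of $P'$ and meets no part earlier than $P'$. The proof of Theorem~\ref{thm:spanner} uses the excluded minor only through the following result.

\begin{theorem}[Bourneuf and Pilipczuk~\cite{BP25}]\label{thm:wcol}
Given a $K_h$-minor-free graph and $\rho>0$, we can compute in polynomial time an ordered partition of its vertices into parts of diameter at most $\rho$ with the following property. For every $L>\rho$, at most $\kappa(h,L/\rho)$ parts are weakly $L$-reachable from any one part, where
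\[
\kappa(h,x):=\binom{h-2+2\lceil4hx\rceil}{h-1}(12+8x)(h-1).
\]
\end{theorem}

Note that $\kappa(h,x)=x^{O(h)}$ for $x\ge2$.

\begin{lemma}\label{lem:single}
Let $k\ge2$ and $0<\eta\le1$, and put $C_1:=3k\cdot\kappa(h,3k^2/\eta)^k$. Given $A\subseteq V$ and $L>0$, we can efficiently compute a subgraph $H_A$ of length at most $C_1|A|L$ such that
\[
\stree_{H_A}(S)\le\stree_G(S)+\eta L
\]
for every $S\subseteq A$ with $|S|\le k$ and $\stree_G(S)\le L$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:wcol} with $\rho:=\eta L/(3k^2)$, and write $\kappa:=\kappa(h,L/\rho)$. Choose a center in each part, and let $\bar v$ be the center of the part containing $v$. The \emph{hubs} of a vertex $s$ are the centers of the parts that are weakly $L$-reachable from the part of $s$. There are at most $\kappa$ of them, all within distance $L+2\rho\le2L$ of $s$.

For each $s\in A$, put into $H_A$ a shortest path from $s$ to $\bar s$. Also put in a shortest Steiner tree~\cite{DW71} for every nonempty set of at most $k$ hubs of $s$. There are at most $\kappa^k$ such sets, and each tree has length at most $2kL$. Hence $\len(H_A)\le|A|(\rho+2kL\kappa^k)\le C_1|A|L$.

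Now fix $S$ as in the statement, with $|S|\ge2$. Let $F$ be a shortest Steiner tree for $S$; all its leaves are in $S$. Write $F[u,v]$ for the path of $F$ from $u$ to $v$. Order $V$ linearly so that the vertices of earlier parts are smaller. Then:
\begin{equation}\label{eq:hub}
\text{if $s\in S$ and $z$ is the smallest vertex of $F[s,z]$, then $\bar z$ is a hub of $s$.}
\end{equation}
Let $Z$ consist of the smallest vertices of the paths $F[s,s']$ for $s,s'\in S$. Allowing $s=s'$, we have $S\subseteq Z$ and $|Z|\le k^2$. Cutting $F$ at the vertices of $Z$ splits it into edge-disjoint subtrees, which we call \emph{pieces}. The vertices of $Z$ in a piece are exactly its leaves. If $m_P\ge2$ is the number of leaves of the piece $P$, then $\sum_P(m_P-1)=|Z|-1$, and so $\sum_Pm_P\le2k^2$.

We claim that, for each piece $P$, the centers of its leaves are at most $k$ hubs of a single terminal. Let the leaves be $z_1>z_2>\dots>z_m$. Each $z_i$ is the smallest vertex of a path of $F$ between two terminals of $S$. This path splits at $z_i$ into two halves, possibly trivial, and at most one of them uses the unique edge of $P$ at $z_i$. So there is $s_i\in S$ such that $F[s_i,z_i]$ meets $P$ only in $z_i$ and has $z_i$ as its smallest vertex. The $s_i$ lie in different components of $F-E(P)$, whence $m\le k$.

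For $i\ge2$, the path $F[s_1,s_i]$ is the concatenation of $F[s_1,z_1]$, $F[z_1,z_i]$ and $F[z_i,s_i]$. Its smallest vertex belongs to $Z$, so it is not an inner vertex of $F[z_1,z_i]$. It is therefore $\min\{z_1,z_i\}=z_i$. Thus $z_i$ is the smallest vertex of $F[s_1,z_i]$, and this also holds for $i=1$. By~\eqref{eq:hub}, all of $\bar z_1,\dots,\bar z_m$ are hubs of $s_1$, which proves the claim.

Consequently $H_A$ contains, for each piece $P$, a tree of length at most $\len(P)+m_P\rho$ through the centers of its leaves. If two pieces share a vertex $z$, their trees share $\bar z$. So the union of these trees is connected, and it contains $\bar s$ for all $s\in S$. Adding the paths from $s$ to $\bar s$ connects $S$ with total length at most $\len(F)+2k^2\rho+k\rho\le\len(F)+\eta L$.
\end{proof}

\subsection{Combining the scales}\label{sec:multi}
Applying Lemma~\ref{lem:single} to a net of the terminals at every scale would lose a logarithmic factor. We avoid this by applying it only where we can pay for it. Fix $k\ge2$ and $0<\eps\le1$. Let $\delta$ be the largest power of $1/2$ with $\delta\le\eps/(30k)$, and let $C_1$ be the constant of Lemma~\ref{lem:single} for $\eta=\delta$.

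We regard each edge as a segment of its length, so that distances are also defined for points inside edges. A \emph{scaffold of radius $\rho$} for a subgraph $H$ is a finite tree $Y$ with edge lengths, together with an \emph{anchor} $a(t)\in Y$ for every terminal $t$. We require that there be a map $\phi$ from the points of $Y$ to the points of $H$ such that
\[
\dist_H(\phi(y),\phi(y'))\le\dist_Y(y,y')\quad\text{and}\quad\dist_H(t,\phi(a(t)))\le\rho
\]
for all $y,y'\in Y$ and $t\in T$. The tree $Y$ need not be a subgraph of $G$, and $\phi$ is used only in the analysis. A scaffold remains valid when $H$ grows. Moving anchors along $Y$ by at most $x$ increases the radius by at most $x$.

A \emph{round at scale $L$} starts with a scaffold of radius $r:=\delta L$. It enlarges $H$ and replaces the scaffold by a shorter one, in three phases.

\paragraph{Trimming}
Root $Y$ at a vertex $o$. If all points of $Y$ are at distance less than $r$ from $o$, the round \emph{halts} and does nothing. Otherwise, keep the points that have a descendant at distance at least $r$. They form a subtree $Y'$ that contains $o$, and every point of $Y$ is within distance $r$ of $Y'$. Move every anchor to the nearest point of $Y'$. The radius is now at most $2r$. Writing $\ell(u,v):=\dist_{Y'}(a(u),a(v))$ for terminals $u$ and $v$, we get
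\begin{equation}\label{eq:dominate}
\dist_H(u,v)\le\ell(u,v)+4r.
\end{equation}
Let $b\ge1$ be the number of points of $Y'$ with no proper descendant in $Y'$. A path of length $r$ was removed below each of them, and these paths are disjoint. So trimming saves length at least $br$. Call a point of $Y'$ a \emph{node} if its degree is not two. There are at most $2b$ nodes: the $b$ lowest points, at most $b-1$ branching points, and the root.

\paragraph{Selection}
Let $N\subseteq T$ be maximal such that $\ell(u,v)\ge r$ for all distinct $u,v\in N$. A pair $u,v\in N$ is a \emph{shortcut} if
\[
\dist_G(u,v)\le2L\quad\text{and}\quad\ell(u,v)>\dist_G(u,v)+5r.
\]
A terminal of $N$ is \emph{loose} if it belongs to a shortcut. It is \emph{active} if its anchor is within distance $3L$, in $Y'$, of a node or of the anchor of a loose terminal. Let $A$ be the set of active terminals. Add to $H$ the subgraph $H_A$ of Lemma~\ref{lem:single}, with scale $2L$ and $\eta=\delta$.

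\paragraph{Rerouting}
Choose a maximal set $X$ of loose terminals whose anchors are at distance more than $3L$ from all nodes and more than $6L$ from each other. For $x\in X$, the ball $I_x$ of radius $3L$ around $a(x)$ in $Y'$ is a path of length $6L$ without nodes. These paths are pairwise disjoint. For each $x\in X$, fix a terminal $x'$ that forms a shortcut with $x$. Draw an arrow from $x$ to $y\in X\setminus\{x\}$ if $a(x')\in I_y$. At most one arrow leaves each $x$, so the graph of arrows can be $3$-colored greedily. Let $X_0$ be a largest color class.

Process the terminals $x\in X_0$ one by one. Add to $H$ a shortest path of $G$ from $x$ to $x'$. In the current tree, let $J_x$ be the initial part of the path from $a(x)$ to $a(x')$ that lies in $I_x$. Delete the interior of $J_x$, and add a new edge from $a(x)$ to $a(x')$ of length $\dist_G(x,x')+4r$. Move the anchors in the deleted interior to $a(x)$.

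\medskip
We first show that a round serves all small sets of terminals at its scale.

\begin{lemma}\label{lem:stretch}
Let $S\subseteq T$ satisfy $|S|\le k$ and $L/2<\stree_G(S)\le L$. After a round at scale $L$ that does not halt, $\stree_H(S)\le(1+\eps)\stree_G(S)$. If the round halts, every set of at most $k$ terminals has $\stree_G\le L/2$.
\end{lemma}

\begin{proof}
If the round halts, any two terminals are within distance $4r$ in $H$, and $4kr\le L/2$.

Otherwise, replace each $t\in S$ by a terminal $t'\in N$ with $\ell(t,t')<r$, and call the resulting set $S'$. By~\eqref{eq:dominate}, $\dist_H(t,t')\le5r$. Hence
\begin{equation}\label{eq:net}
\stree_H(S)\le\stree_H(S')+5kr\quad\text{and}\quad\stree_G(S')\le\stree_G(S)+5kr\le2L.
\end{equation}
We claim that $\stree_H(S')\le\stree_G(S')+5kr$. If $S'\subseteq A$, this follows from Lemma~\ref{lem:single}, whose error is $2\delta L=2r$.

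Suppose instead that some $x\in S'$ is not active. The ball of radius $3L$ around $a(x)$ contains no node, so it is a path. It also contains no anchor of a loose terminal. In particular $x$ is not loose, and every $u\in S'$ has $\ell(x,u)\le\dist_G(x,u)+5r\le3L$. So the anchors of $S'$ all lie on this path, and no terminal of $S'$ is loose. Let $u_1,\dots,u_m$ list $S'$ in the order of the path. By~\eqref{eq:dominate}, and because $u_1,u_m$ is not a shortcut,
\[
\stree_H(S')\le\sum_{i<m}\dist_H(u_i,u_{i+1})\le\ell(u_1,u_m)+4(k-1)r\le\dist_G(u_1,u_m)+(4k+1)r.
\]
Since $\dist_G(u_1,u_m)\le\stree_G(S')$, the claim follows.

Together with~\eqref{eq:net}, this gives $\stree_H(S)\le\stree_G(S)+15k\delta L\le(1+30k\delta)\,\stree_G(S)$.
\end{proof}

Next we show that the round is paid for by the shortening of the scaffold.

\begin{lemma}\label{lem:cost}
A round at scale $L$ that does not halt ends with a scaffold of radius $4L$. If it decreases the length of the scaffold by $\Delta$, then it increases the length of $H$ by at most $122\,C_1\delta^{-2}\Delta$.
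\end{lemma}

\begin{proof}
Consider the moment when $x\in X_0$ is processed. An earlier terminal $y\in X_0$ deleted points only from $I_y$, and attached an edge only at $a(y)$ and $a(y')$. Since the balls are disjoint and no arrow joins $x$ and $y$, we have $a(y),a(y')\notin I_x$ and $a(x),a(x')\notin I_y$. So $I_x$ is still intact, all its points still have degree two, and the anchors of $x$ and $x'$ have not moved.

The new edge closes a unique cycle. This cycle contains $J_x$, and nothing is attached to the interior of $J_x$. The result is therefore a tree. We extend $\phi$ by mapping the new edge onto a walk of $H$ from $\phi(a(x))$ through $x$ and $x'$ to $\phi(a(x'))$, of length at most $\dist_G(x,x')+4r$. The extended map does not increase the length of any path, so it does not increase distances. Each anchor moves at most once during rerouting, and by at most $3L$. The final radius is thus at most $2r+3L\le4L$.

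If $a(x')\in I_x$, then $J_x$ has length $\ell(x,x')>\dist_G(x,x')+5r$. Otherwise it has length $3L\ge\dist_G(x,x')+5r$. In both cases the tree becomes shorter by at least $r$. Including the trimming,
\[
\Delta\ge(b+|X_0|)\,r.
\]

It remains to count the active terminals. Let $Z$ consist of the nodes of $Y'$ and the anchors of $X$, all taken before rerouting. Then
\[
|Z|\le2b+3|X_0|\le3\Delta/r.
\]
By the maximality of $X$, the anchor of every loose terminal is within $6L$ of $Z$. So the anchor of every active terminal is within $9L$ of $Z$. If $Y'$ is a single point, then $|A|\le1$. Otherwise $Z$ cuts $Y'$ into $|Z|-1$ paths, and every active anchor lies on one of these paths within $9L$ of one of its two ends. The anchors of $N$ are at least $r$ apart, so each end accounts for at most $9/\delta+1\le10/\delta$ of them. In both cases $|A|\le20|Z|/\delta\le60\Delta/(\delta^2L)$. The length added to $H$ is at most
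\[
C_1|A|\cdot2L+|X_0|\cdot2L\le120\,C_1\delta^{-2}\Delta+2\delta^{-1}\Delta.\qedhere
\]
\end{proof}

A scaffold of radius $4L$ can start a round at scale $4L/\delta$. We therefore split the powers of two into $\mu:=\log_2(4/\delta)$ geometric progressions, and use a separate scaffold for each; see Algorithm~\ref{alg:spanner}.

\begin{algorithm}
\caption{\algo{Steiner-Spanner}\label{alg:spanner}}
\textbf{Input:} Graph $G$, terminals $T$, parameters $k$ and $\eps$\\
\textbf{Output:} Subgraph $H$
\begin{algorithmic}[1]
\STATE Let $Y_0$ be a $2$-approximate Steiner tree for $T$, and let $H\gets Y_0$.
\FOR{$j=0,1,\dots,\mu-1$}
\STATE Let $L\gets2^j$ and $Y\gets Y_0$, with $a(t)\gets t$ for all $t\in T$.
\REPEAT
\STATE Perform a round at scale $L$, updating $H$, $Y$ and the anchors.
\STATE Let $L\gets2^\mu L$.
\UNTIL{the round halts}
\ENDFOR
\STATE Output $H$.
\end{algorithmic}
\end{algorithm}

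\begin{proof}[Proof of Theorem~\ref{thm:spanner}]
We first analyze Algorithm~\ref{alg:spanner}. Every $S\subseteq T$ with $2\le|S|\le k$ has $L/2<\stree_G(S)\le L$ for some $L=2^i$ with $i\ge0$. By Lemma~\ref{lem:stretch}, the progression containing $L$ cannot halt at or before this scale, and the output satisfies $\stree_H(S)\le(1+\eps)\stree_G(S)$. Within one progression, the decreases $\Delta$ sum to at most $\len(Y_0)$. Lemma~\ref{lem:cost} then gives
\[
\len(H)\le(1+122\,\mu\,C_1\delta^{-2})\cdot2\,\stree_G(T).
\]
A progression halts at the latest when $r>\len(Y_0)$, so the number of rounds is polynomial. Each round adds $O(|T|)$ vertices and edges to the scaffold, and all lengths remain integer multiples of $\delta$. Hence the algorithm is efficient.

Borchers and Du~\cite{BD97} proved the following for every graph $G$, vertex set $S$ and $k\ge2$. There are subsets $S_1,S_2,\ldots$ of $S$, each of size at most $k$, that form a connected hypergraph on $S$ and satisfy
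\[
\sum_i\stree_G(S_i)\le\Bigl(1+\frac1{\lfloor\log_2k\rfloor}\Bigr)\stree_G(S).
\]
Run Algorithm~\ref{alg:spanner} with $k:=2^{\lceil3/\eps\rceil}$ and accuracy $\eps/3$. For every $S\subseteq T$ we obtain
\[
\stree_H(S)\le\sum_i\stree_H(S_i)\le(1+\eps/3)^2\,\stree_G(S)\le(1+\eps)\,\stree_G(S).
\]
Finally, $C_1=(k/\eps)^{O(hk)}$, which gives the stated bound on $C(h,\eps)$.
\end{proof}

\section{Efficient PTASs on minor-free graphs}\label{sec:ptas}
In \pctsp a solution is a closed walk from the root, and in \pcs it is any walk that starts at the root. Edges are counted with multiplicity, and a demand is satisfied if the walk visits it. These are not special cases of \spcsf, so we go through the reduction again. The argument also allows submodular penalties.

\begin{proof}[Proof of Theorem~\ref{thm:main} for tours and strolls]
Define $\gamma$, $U$, $F_0$, $\D'$ and $\pi'$ as before. Let $T$ consist of the root and the vertices of the demands in $\D'$. The forest $F_0$ connects $T$. Applying Theorem~\ref{thm:restrict} to the edge set of an optimal walk shows that $\stree_G(T)\le4\gamma^{-1}\OPT$. Let $H$ be the spanner of $T$ with accuracy $\gamma$. In the optimal walk, replace each stretch between consecutive visits to $T$ by a shortest path of $H$, and drop whatever follows the last visit. By the second part of Theorem~\ref{thm:restrict}, the optimum $\OPT'$ of $(H,\D',\pi')$ obeys $\OPT'+\pi(U)\le(1+2\gamma)\OPT$.

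As before, contract a set $E_0$ of length at most $\gamma\,\OPT$ and solve the resulting instance of bounded treewidth. To lift the walk to $H$, add a spanning tree of every component of $E_0$ that it visits. For a stroll, also choose an endpoint in the last component. In each component an even number of vertices now have a degree of the wrong parity, and doubling some edges of the spanning tree corrects them. An Euler trail of the resulting multigraph is a solution, and the lifting adds at most $2\,\len(E_0)$. The ratio is at most $\alpha(1+2\gamma)+2\gamma\le\alpha+\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ptas}]
On graphs of treewidth $w$, standard dynamic programming solves \prob{Steiner Tree}, \pcst, \pctsp and \pcs exactly in time $f(w)|\I|^{O(1)}$; see \cite[Appendix~B]{BHM10}. For \prob{Steiner Forest}, Feldmann and Lampis~\cite{FL24} compute a $(1+\eps)$-approximation in time $f(w,\eps)|\I|^{O(1)}$. Now apply Theorem~\ref{thm:main}.
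\end{proof}

\section{A $(3/2+\eps)$-approximation for \pcsf}\label{sec:pcsf}
By Theorem~\ref{thm:main}, it is enough to treat graphs of bounded treewidth. Let $\pi_d$ be the penalty of the demand $d$, and fix an integer $q\ge1$. The PTAS for \prob{Steiner Forest} in~\cite{BHM11} describes a component by a few centers and a radius, and glues components that are close relative to their sizes. We use both ideas. The change is that we charge the radius to the component, so that the gluing can be postponed until after the dynamic program.

A \emph{label} is a pair $(N,\rho)$, where $N$ is a nonempty set of at most $q$ vertices and $\rho$ is a finite distance between two vertices of $G$, possibly zero. A \emph{labeled subgraph} $X$ is a spanning subgraph of $G$ in which every component $K$ has a label $(N_K,\rho_K)$ with $N_K\subseteq V(K)$. Isolated vertices count as components. We put
\[
\price(X):=\len(X)+\sum_K\rho_K.
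\]
A demand $d=\{s,t\}$ has two \emph{ends}, one at $s$ and one at $t$. We say that $X$ \emph{serves} the end at $s$ if the component $K$ containing $s$ has $\dist_G(t,N_K)\le\rho_K$. This condition depends only on the label at $s$. The next two lemmas relate serving to satisfying.

\begin{lemma}\label{lem:label}
Every spanning forest $F$ can be labeled so that $\price(F)\le(1+2/q)\len(F)$ and both ends of every demand satisfied by $F$ are served.
\end{lemma}

\begin{proof}
For a component $K$, cut an Euler tour of the doubled tree $K$ into $q$ arcs of equal length. Form $N_K$ by choosing one vertex from each arc that contains a vertex. Let $\rho_K:=\max_{v\in V(K)}\dist_G(v,N_K)$. Then $\rho_K\le2\,\len(K)/q$, and both ends of any demand inside $K$ are served.
\end{proof}

\begin{lemma}\label{lem:glue}
Given labeled subgraphs $X_1,\dots,X_j$, we can compute in polynomial time a subgraph of length at most $\sum_i\price(X_i)$ that satisfies every demand whose two ends are both served. The two ends may be served by different $X_i$.
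\end{lemma}

\begin{proof}
Form an auxiliary graph whose vertices are the components of all the $X_i$. Join $K$ and $K'$ if $\dist_G(K,K')\le\min\{\rho_K,\rho_{K'}\}$. Take a maximal spanning forest of this graph and root each of its trees. To the union of the $X_i$ add, for every non-root $K$, a shortest path from $K$ to its parent. This path has length at most $\rho_K$, which gives the length bound.

Suppose that the end at $s$ is served by a component $K\ni s$, and the end at $t$ by a component $K'\ni t$. Then $\dist_G(K,K')\le\dist_G(N_K,t)\le\rho_K$, and symmetrically $\dist_G(K,K')\le\rho_{K'}$. So $K$ and $K'$ are equal or adjacent in the auxiliary graph, and the output connects $s$ and $t$.
\end{proof}

When penalties are attached to ends, the problem can be solved exactly. The dynamic program is in Appendix~\ref{app:dp}.

\begin{lemma}\label{lem:dp}
Suppose that $G$ has treewidth at most $w$, and that every end $e$ has a weight $y_e\ge0$. For fixed $w$ and $q$, we can find in polynomial time a labeled subgraph $X$ that minimizes $\price(X)+\sum_{e\text{ not served by }X}y_e$.
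\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:pcsf}]
Let $G$ have bounded treewidth. Consider the following linear program, with a variable $\lambda_X$ for every labeled subgraph $X$:
\begin{align*}
\text{minimize}\quad&\sum_X\lambda_X\,\price(X)+\sum_d\pi_dz_d\\
\text{subject to}\quad&\sum_{X\text{ not serving }e}\lambda_X\le z_d&&\text{for every demand $d$ and each end $e$ of $d$},\\
&\sum_X\lambda_X=1,\qquad\lambda,z\ge0.
\end{align*}
By Lemma~\ref{lem:label}, its value is at most $(1+2/q)\OPT$. Its dual maximizes $\tau$ subject to $y\ge0$, to $y_e+y_{e'}\le\pi_d$ for the two ends $e,e'$ of each demand $d$, and to
\[
\tau\le\price(X)+\sum_{e\text{ not served by }X}y_e\qquad\text{for every }X.
\]
Lemma~\ref{lem:dp} is a separation oracle for the dual. The ellipsoid method~\cite{GLS88} therefore finds, in polynomial time, an optimal primal solution $(\lambda,z)$ with polynomial support. Put $P:=\sum_X\lambda_X\price(X)$.

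Draw $X_1$ and $X_2$ independently from the distribution $\lambda$. Let $F_1$ be the output of Lemma~\ref{lem:glue} on $X_1$ alone, and $F_2$ its output on $X_1$ and $X_2$. An end of $d$ is unserved by $X_1$ with probability at most $z_d$, and by both samples with probability at most $z_d^2$. A union bound over the two ends gives
\[
\mathbb{E}[\cost(F_1)]\le P+\sum_d\pi_d\min\{1,2z_d\},\qquad
\mathbb{E}[\cost(F_2)]\le2P+\sum_d\pi_d\min\{1,2z_d^2\}.
\]
For every $z\ge0$ we have
\[
\min\{1,2z\}+\min\{1,2z^2\}\le3z.
\]
Indeed, $2z+2z^2\le3z$ for $z\le1/2$; next, $1+2z^2-3z=(2z-1)(z-1)\le0$ for $1/2\le z\le1$; and $2\le3z$ for $z\ge1$. Hence
\[
\mathbb{E}\Bigl[\frac{\cost(F_1)+\cost(F_2)}2\Bigr]\le\frac32\Bigl(P+\sum_d\pi_dz_d\Bigr)\le\Bigl(\frac32+\frac3q\Bigr)\OPT.
\]
The algorithm tries all pairs $X_1,X_2$ in the support of $\lambda$ and returns the cheapest $F_1$ or $F_2$ that it finds. With $q:=\lceil6/\eps\rceil$, this is a $(3/2+\eps/2)$-approximation for bounded treewidth. Theorem~\ref{thm:main}, applied with $\eps/2$, extends it to $K_h$-minor-free graphs.
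\end{proof}

\appendix

\section{Graph-theoretic conventions}\label{app:defs}
A graph is $K_h$-minor-free if the complete graph $K_h$ cannot be obtained from it by deleting vertices, deleting edges and contracting edges. Every minor-closed class other than the class of all graphs is $K_h$-minor-free for some $h$. We write $\delta(S)$ for the set of edges with exactly one endpoint in $S$. A vertex that a subgraph does not touch is regarded as an isolated vertex of it. A solution may contain cycles, since removing them does not increase its cost.

When edges are contracted, the demands keep their identities and their penalties. Two demands may then have the same vertices, and a demand whose two vertices coincide is always satisfied. If distinct pairs are preferred, one can move the ends to new leaves attached by edges of length zero.

A \emph{tree decomposition} of $G$ assigns a \emph{bag} of vertices to each node of a tree. Every edge must lie in some bag, and the bags containing any one vertex must form a nonempty subtree. Its width is the largest bag size minus one, and the \emph{treewidth} of $G$ is the least possible width. For fixed treewidth we can compute in polynomial time a rooted decomposition of that width in the usual nice form. The root and the leaves have empty bags. Every inner node introduces a vertex, introduces an edge, forgets a vertex, or joins two children with the same bag. Each edge is introduced exactly once.

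\section{Labeled subgraphs on bounded-treewidth graphs}\label{app:dp}
\begin{proof}[Proof of Lemma~\ref{lem:dp}]
Compute all distances in $G$ and a nice tree decomposition. For a node $i$, let $G_i$ consist of the vertices and edges introduced at or below $i$. A \emph{partial solution} at $i$ is a spanning subgraph of $G_i$ with a label on each component. A component is \emph{closed} if it avoids the bag of $i$. A closed component with label $(N,\rho)$ must contain $N$, while the other components need not yet do so. The \emph{value} of a partial solution is the sum of its length, the radii of its closed components, and the weights of the unserved ends at forgotten vertices.

The \emph{state} of a partial solution records
\begin{itemize}
\item the partition of the bag into components,
\item the label $(N,\rho)$ of each of these components, and
\item for each of these components, the vertices of $N$ that it contains.
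\end{itemize}
With $n=|V|$, there are at most $n^{q+2}$ labels, and hence $n^{O(wq)}$ states per node. We store the least value for each state. A leaf has a single state, of value zero. The other nodes are handled as follows.
\begin{description}
\item[Introduce vertex] The new vertex $v$ forms a component with an arbitrary label $(N,\rho)$, and this component contains $N\cap\{v\}$.
\item[Introduce edge] The edge may be skipped. If its endpoints carry the same label, it may instead be bought at its length. Their components are then merged, and the recorded subsets of $N$ are united.
\item[Forget vertex] We pay the weights of the ends at the forgotten vertex $v$ that the label of $v$ does not serve. If $v$ was the last bag vertex of its component, we require that all of $N$ has been recorded, and we pay $\rho$.
\item[Join] Two states can be combined if they give the same label to every bag vertex. Components that share a vertex are merged, their recorded subsets are united, and the values are added. No edge, forgotten vertex or closed component is counted twice.
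\end{description}
Each rule turns partial solutions at the children into a partial solution at $i$ with the stated value. Conversely, a partial solution at $i$ restricts to partial solutions at the children, with each component inheriting its label, and the corresponding rule recovers it from them. By induction the table is correct. At the root all vertices are forgotten and all components are closed. The partial solutions there are exactly the labeled subgraphs, and their value is the objective of the lemma.
\end{proof}

\end{document}
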